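# Degree-uniform inf-sup stability of Taylor–Hood and Scott–Vogelius elements in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Taylor–Hood elements are inf-sup stable uniformly in both the mesh size and the polynomial degree, in every dimension, under the usual mesh assumption. The same holds for their locally mass conserving enrichment by piecewise constants. We also prove that on every tetrahedral mesh the Scott–Vogelius inf-sup constant is bounded below independently of the degree. On Alfeld and Freudenthal meshes the bound is independent of the mesh size too. The proofs combine the overlapping patch argument of Thatcher and Silvester with a new right inverse of the divergence on a simplex. This inverse preserves polynomials, satisfies the full Dirichlet condition, and is bounded from $L^2$ to $H^1$ independently of the degree.

## 1. Introduction

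Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a bounded connected Lipschitz polyhedron. Let $\mathcal T$ be a conforming simplicial mesh in which the ratio of diameter to inradius of each element is at most $\sigma$. We write $\|\cdot\|$ for the $L^2$ norm, $L^2_0$ for the functions of mean zero, and $\mathbb P_n$ for the polynomials of degree at most $n$. The velocity space is
$$V_k=\{v\in H^1_0(\Omega)^d:\ v|_T\in\mathbb P_k^d\ \text{ for all }T\in\mathcal T\}.$$
We consider three pressure spaces.

- **Taylor–Hood:** $Q_k^{TH}$ consists of the continuous piecewise $\mathbb P_{k-1}$ functions of mean zero.
- **Enriched Taylor–Hood:** $Q_k^{LC}$ consists of the mean-zero sums of a continuous piecewise $\mathbb P_{k-1}$ function and a piecewise constant.
- **Scott–Vogelius:** the pressure space is $\operatorname{div}V_k$.

The stability of the discrete Stokes problem is governed by
$$\beta(V_k,Q)=\inf_{0\ne q\in Q}\ \sup_{0\ne v\in V_k}\frac{(\operatorname{div}v,q)}{\|\nabla v\|\,\|q\|}.$$
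A lower bound independent of $k$ and of the mesh size makes the $p$- and $hp$-versions of the method quasi-optimal. We prove such bounds in three dimensions.

### 1.1 Previous results

**Taylor–Hood, fixed degree.** Stability for $k=2$ is due to Bercovier and Pironneau [3] and Verfürth [28]. Boffi [6] proved it for each $k\ge2$ in two and three dimensions, assuming in three dimensions that each tetrahedron has an interior vertex. Fortin operators were constructed for $k=2$ in all dimensions by Diening, Storn and Tscherpel [11], and recently for $k\ge d$ by Eickmann and Tscherpel [14]. The enriched element was analysed by Thatcher and Silvester [27] and by Boffi, Cavallini, Gardini and Gastaldi [7].

**Scott–Vogelius in three dimensions, fixed degree.** Stability uniform in the mesh size is known on special meshes. On Alfeld splits it holds for $k\ge3$ [29, 19]. On Freudenthal meshes Zhang [30] proved it for $k\ge6$. The cases $k=4,5$, conjectured in [17], were settled in 2026 [12, 21]. In these results the constant may depend on $k$.

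**Uniformity in the degree.** In two dimensions, uniform bounds were proved by Lederer and Schöberl [20] for $H(\operatorname{div})$-conforming elements, and by Ainsworth and Parker [1, 2] for conforming divergence-free elements with $k\ge4$. Parker and Süli [23] extended the right inverse to $L^p$. Degree-uniform bounds for planar Taylor–Hood elements can be deduced from [1, 2].

On a tetrahedron, degree-uniform right inverses of the divergence are known without boundary conditions [10]. They are also known in the $H(\operatorname{div})$ norm with prescribed normal trace; see [15]. Neither result gives a velocity in $H^1_0$. For uniformly stable tensor-product elements see [4].

To my knowledge, no degree-uniform bound was known for any of the three pairs above on tetrahedral meshes.

### 1.2 New results

Call an edge *interior* if it is not contained in $\partial\Omega$. For Taylor–Hood elements we assume:

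> **(H)** In each element, the interior edges form a connected graph on all $d+1$ vertices.

This holds if every element has an interior vertex. For $d=2$ it says that no triangle has two sides on the boundary.

**Theorem 1.** Under (H) there is $\beta_0>0$, depending only on $\Omega$ and $\sigma$, such that
$$\beta(V_k,Q_k^{TH})\ge\beta_0\quad\text{for all }k\ge2,\qquad \beta(V_k,Q_k^{LC})\ge\beta_0\quad\text{for all }k\ge d .$$

Let $\gamma_k(\mathcal T)$ be the least constant such that every $q\in\operatorname{div}V_k$ equals $\operatorname{div}v$ for some $v\in V_k$ with $\|\nabla v\|\le\gamma_k(\mathcal T)\|q\|$. It is the reciprocal of the Scott–Vogelius inf-sup constant.

**Theorem 2.** Let $d=3$.

(a) For every mesh, $\sup_{k\ge1}\gamma_k(\mathcal T)<\infty$. More precisely, $\gamma_k(\mathcal T)\le C(\Omega,\sigma)\,\Theta^2$ for all $k\ge6$. Here $\Theta<\infty$, defined in Section 5, depends only on the shapes of the vertex and edge patches.

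(b) If $\mathcal T$ is the Alfeld (barycentric) split of a mesh with shape constant $\sigma$, then $\gamma_k(\mathcal T)\le C(\Omega,\sigma)$ for all $k\ge3$.

(c) On the uniform Freudenthal meshes of the unit cube, $\gamma_k(\mathcal T)$ is bounded by an absolute constant for all $k\ge4$ and all mesh sizes.

The underlying local result is the following.

**Theorem 3.** Let $T$ be a $d$-simplex and $k\ge1$. Suppose that $q\in\mathbb P_{k-1}$ has mean zero on $T$ and vanishes on all $(d-2)$-dimensional faces. Then there is $v\in\mathbb P_k^d\cap H^1_0(T)^d$ with
$$\operatorname{div}v=q,\qquad\|\nabla v\|_T\le C\|q\|_T,$$
where $C$ depends only on $d$ and the shape constant of $T$.

The conditions on $q$ are necessary, since $\nabla v$ vanishes wherever two facets meet. The novelty claimed for Theorems 1 and 3 is the case $d\ge3$.

### 1.3 Method and credits

Thatcher and Silvester [27] use patches on which the velocities control the pressure only modulo an explicit projection, whose range is larger than the constants. They recover the missing information by letting the patches overlap; see also Stenberg [26].

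We apply this idea to the patch of elements around an interior edge $e$. Our projection $\Pi_e$ averages along chords parallel to $e$. Its range grows with $k$, so the usual finite-dimensional arguments cannot give uniform constants. We show that the patch controls $q-\Pi_eq$ uniformly in $k$. A spectral gap inequality, valid on all of $L^2$, then combines the overlapping patches.

Section 2 starts from the regularised Poincaré operator of Costabel and McIntosh [10] and uses a Fourier estimate in the style of Durán [13]. Section 3 uses the averages and the inclusion–exclusion formula of the bubble transform of Falk and Winther [16]. Dividing by barycentric coordinates before averaging is a device of Muñoz-Sola [22]. The order of the corrections in Section 5 follows [24, 30].

### 1.4 Notation and standard facts

For a vertex $z_i$, the symbol $\lambda_i$ denotes its barycentric coordinate or, on a mesh, its hat function. We identify a face with its set $S$ of vertex indices and write
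$$b_S=\prod_{i\in S}\lambda_i,\qquad\rho_S=1-\sum_{i\in S}\lambda_i .$$
On a single simplex, $b=\lambda_0\cdots\lambda_d$ and $\hat b_i=b/\lambda_i$. The union of the elements containing a face $f$ is $\omega_f$.

**No constant $C$ or $c$ depends on a polynomial degree.** In Sections 2 and 3 we work on a reference simplex $T$. The results transfer to mesh elements by affine maps, with the Piola transform for vector fields. Elements sharing a vertex are bounded in number and comparable in size.

We use two standard facts. Let $q\in L^2_0(\Omega)$, and let $h$ be the local mesh size. The constants depend on $\Omega$ and $\sigma$.

**(F1)** [18, 25] There are $u\in H^1_0(\Omega)^d$ and $w\in V_1$ with $\operatorname{div}u=q$ and $\|\nabla w\|+\|h^{-1}(u-w)\|\le C\|q\|$.

**(F2)** [5] There is $w\in V_d$ with $\int_T\operatorname{div}w=\int_Tq$ for all $T\in\mathcal T$ and $\|\nabla w\|\le C\|q\|$.

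The second follows from the first by adding normal facet bubbles to match the fluxes of $u$.

## 2. Pressures vanishing on the boundary of a simplex

Put $X_n=b\,\mathbb P_n$ and $X_n^0=X_n\cap L^2_0(T)$.

**Proposition 4.** For every $n\ge0$ and $q\in X_n^0$ there is $v\in b\,\mathbb P_{n+1}^d$ with $\operatorname{div}v=q$ and $\|\nabla v\|\le C\|q\|$.

We first solve $\operatorname{div}v=q-Pq$ for an explicit operator $P$ that does not depend on $n$. We then show that a suitable product of such operators is compact up to an error of small norm.

### 2.1 An identity

Let $\theta\ge0$ be smooth, with $\int\theta=1$ and compact support $Y\subset\operatorname{int}T$. For $y\in Y$ write $y_j=\lambda_j(y)$, and let $c=\min_j\min_{y\in Y}y_j>0$. For $0\le s\le1$ define the affine map
$$Ax=A_i^{s,y}x=x+s\lambda_i(x)(y-z_i).$$
With $\kappa=1-s(1-y_i)\ge c$, we have for $x\in T$
$$\lambda_i(Ax)=\kappa\lambda_i(x),\qquad\lambda_j(Ax)\ge\lambda_j(x)\quad(j\ne i),\qquad\det\nabla A=\kappa. \tag{1}$$
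In particular $A(T)\subset T$. Define
$$E_iq(x)=\int\theta(y)\,y_i\int_0^1\frac{b(x)}{b(A_i^{s,y}x)}\,q(A_i^{s,y}x)\,ds\,dy,\qquad P=\sum_{i=0}^dE_i .$$
These operators map each $X_n$ into itself. By (1),
$$\Big\|\frac{b}{b\circ A}\,q\circ A\Big\|\le\kappa^{-3/2}\|q\|. \tag{2}$$
Integrating in $s$ gives
$$\|E_i\|_{L^2\to L^2}\le\max_{y\in Y}\frac{2\sqrt{y_i}}{1+\sqrt{y_i}}\le1. \tag{3}$$

For $q=bp\in X_n$ set
$$H_y(x)=\int_0^1t^{2d}p\big(y+t(x-y)\big)\,dt,\qquad\tilde H_{i,y}(x)=\int_0^1H_y(A_i^{s,y}x)\,ds,$$
$$Dq=b\sum_{i=0}^d(x-z_i)\int\theta(y)\,y_i\,\big(H_y-\tilde H_{i,y}\big)\,dy .$$
Both $H_y$ and $\tilde H_{i,y}$ lie in $\mathbb P_n$, so $Dq\in b\,\mathbb P_{n+1}^d$.

**Lemma 5.** $\operatorname{div}Dq=q-Pq$.

*Proof.* Put $N=2d+1$. Fix $y$ and drop it from the notation. For any point $a$ and polynomial $F$,
$$\operatorname{div}\big(b\,(x-a)F\big)=b\big[(x-a)\cdot\nabla F+NF\big]-\sum_j\lambda_j(a)\,\hat b_jF. \tag{4}$$
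The definition of $H$ gives
$$(x-y)\cdot\nabla H+NH=p. \tag{5}$$
Hence
$$\operatorname{div}\big(b\,(x-y)H\big)=q-\sum_iy_i\hat b_iH. \tag{6}$$

For $A=A_i^{s,y}$ we have
$$(\nabla A)(x-z_i)=(Ax-y)+(1-s)(y-z_i),\qquad \partial_s(Ax)=\lambda_i(x)(y-z_i).$$
Using (5) at the point $Ax$, we obtain
$$(x-z_i)\cdot\nabla\tilde H_i+N\tilde H_i=\int_0^1p(Ax)\,ds+\frac1{\lambda_i}\int_0^1(1-s)\,\partial_s[H(Ax)]\,ds .$$
The last integral equals $\tilde H_i-H$. Thus (4) with $a=z_i$ gives
$$\operatorname{div}\big(b\,(x-z_i)\tilde H_i\big)=b\int_0^1p(Ax)\,ds-\hat b_iH. \tag{7}$$
Multiply (7) by $y_i$, sum over $i$, and subtract from (6). Since $\sum_iy_i(x-z_i)=x-y$, integration against $\theta$ proves the lemma. ∎

### 2.2 The $H^1$ bound

**Lemma 6.** $\|\nabla Dq\|\le C\|q\|$ for all $n$ and all $q\in X_n$, with $C$ depending on $\theta$.

*Proof.* Write $q=bp$. Fix $i$, take $z_i$ as the origin, and put $\vartheta(y)=y_i\theta(y)$. For $0\le\delta\le1$ define
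$$U_\delta g(x)=\int_0^1t^{2d}\int\vartheta(y)\,g\big(tx+(1-t+t\delta)y\big)\,dy\,dt .$$
Then $U_\delta p(x)=\int\vartheta(y)H_y(x+\delta(y-z_i))\,dy$. The $i$th term of $Dq$ is therefore $(x-z_i)F$, where
$$F=b\,U_0p-\hat b_i\int_0^{\lambda_i}U_\delta p\,d\delta .$$
Since $F$ vanishes on $\partial T$, it suffices to bound $\|\nabla F\|$. We have
$$\nabla F=b\,\nabla U_0p-\hat b_i\int_0^{\lambda_i}\nabla U_\delta p\,d\delta+Z, \tag{8}$$
$$Z=\int\vartheta(y)\Big[\sum_j\hat b_jH_y\nabla\lambda_j-\sum_{j\ne i}\hat b_j\tilde H_{i,y}\nabla\lambda_j-\hat b_i\,(H_y\circ A_i^{1,y})\nabla\lambda_i\Big]dy .$$

*Step 1: the term $Z$.* Fix $j$ and let $W=\lambda_j\hat b_j^2$, which vanishes on $\partial T$. Multiply (5) by $WH_y$ and integrate by parts:
$$\int_T(\hat b_jH_y)\,q=\int_TWH_y^2\Big[2d+1-\frac{3d+1}2+\frac{y_j}{2\lambda_j}+\sum_{l\ne j}\frac{y_l}{\lambda_l}\Big]\ge\frac c2\|\hat b_jH_y\|^2 .$$
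So $\|\hat b_jH_y\|\le(2/c)\|q\|$. By (1),
$$\|\hat b_j\,(H_y\circ A_i^{s,y})\|\le c^{-3/2}\|\hat b_jH_y\|\qquad(0\le s\le1).$$
Hence $\|Z\|\le C\|q\|$.

*Step 2: an unweighted estimate.* We claim that, uniformly in $\delta$,
$$\|\nabla U_\delta g\|_{\mathbb R^d}\le C\|g\|_{\mathbb R^d}\qquad\text{for }g\in L^2(\mathbb R^d). \tag{9}$$
With $\mathcal F$ the Fourier transform,
$$\mathcal F(U_\delta g)(\xi)=\int_0^1t^d\,\mathcal F\vartheta\big(-(1-t+t\delta)\xi/t\big)\,\mathcal Fg(\xi/t)\,dt .$$
Let $\mu(t,\xi)=|\xi|\,(1+(1-t)|\xi|/t)^{-2}$. Since $\mathcal F\vartheta$ decays rapidly,
$$|\xi|\,|\mathcal F(U_\delta g)(\xi)|\le C\int_0^1\mu(t,\xi)\,|\mathcal Fg(\xi/t)|\,dt .$$
Both $\mu(t,\xi)$ and $\mu(t,t\xi)$ are at most $|\xi|(1+(1-t)|\xi|)^{-2}$, whose integral over $0<t<1$ is at most $1$. The Cauchy–Schwarz inequality and the substitution $\xi=t\eta$ give
$$\int|\xi|^2|\mathcal F(U_\delta g)|^2d\xi\le C\int\!\!\int_0^1t^d\mu(t,t\eta)\,|\mathcal Fg(\eta)|^2\,dt\,d\eta\le C\|g\|^2 .$$
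This proves (9).

*Step 3: monotone weights.* Let $w\ge0$ be lower semicontinuous on $(0,\infty)^{d+1}$ and nondecreasing in each variable. Suppose that $w=0$ wherever the $i$th variable is at most $\delta$. With $\lambda=(\lambda_0,\dots,\lambda_d)$, we claim that
$$\int_Tw(\lambda)\,|\nabla U_\delta p|^2\le C\int_Tw(\lambda/c)\,p^2, \tag{10}$$
where $C$ is independent of $w$ and $\delta$.

For $a>0$ consider the open sets
$$O_a=\{x\in\operatorname{int}T:w(\lambda(x))>a\},\qquad O_a'=\{x\in\operatorname{int}T:w(\lambda(x)/c)>a\}.$$
Let $x\in O_a$. Then $s=\delta/\lambda_i(x)\le1$, and $U_\delta p(x)$ uses only the values of $p$ at the points $x'=(1-t)y+tA_i^{s,y}x$. By (1), $\lambda_j(x')\ge c\lambda_j(x)$ for every $j$, so $x'\in O_a'$.

Thus $U_\delta p=U_\delta(p\,1_{O_a'})$ on $O_a$, and (9) gives $\int_{O_a}|\nabla U_\delta p|^2\le C\int_{O_a'}p^2$. Integration over $a>0$ proves (10).

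*Step 4: conclusion.* Taking $\delta=0$ and $w=b^2$ in (10) bounds the first term of (8). For the second take $w_\delta=\hat b_i^2\lambda_i1_{\{\lambda_i>\delta\}}$. By Cauchy–Schwarz and (10),
$$\Big\|\hat b_i\int_0^{\lambda_i}\nabla U_\delta p\,d\delta\Big\|^2\le\int_0^1\!\!\int_Tw_\delta(\lambda)|\nabla U_\delta p|^2\,dx\,d\delta\le C\int_Tp^2\int_0^1w_\delta(\lambda/c)\,d\delta\,dx .$$
The last inner integral is at most $c^{-2d-2}b^2$. This proves the lemma. ∎

### 2.3 Removing the remainder

**Lemma 7.** The operators $\lambda_iE_i$ and $E_i\lambda_j-\lambda_jE_i$ are compact on $L^2(T)$. Here $\lambda_j$ acts by multiplication.

*Proof.* We have $\lambda_j(Ax)-\lambda_j(x)=s\lambda_i(x)(y_j-\delta_{ij})$. So each of these operators has the form
$$q\mapsto\lambda_i(x)\int_Y\int_0^1m(s,y)\,\frac{b(x)}{b(Ax)}\,q(Ax)\,ds\,dy$$
with $m$ bounded.

Let $\eta>0$. By (2), the part where $s<\eta$ or $\lambda_i(x)<\eta$ has operator norm at most $C\eta$. On the remaining part, the substitution $y\mapsto A_i^{s,y}x$ has Jacobian $(s\lambda_i(x))^d\ge\eta^{2d}$. That part is thus an integral operator with bounded kernel, and is compact. Let $\eta\to0$. ∎

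**Lemma 8.** $X_n^0\subset\operatorname{div}(b\,\mathbb P_{n+1}^d)$ for each $n\ge0$.

*Proof.* Put $t_{ij}=z_j-z_i$ and
$$Lp=-b^{-1}\operatorname{div}\Big(b\sum_{i<j}\lambda_i\lambda_j(t_{ij}\cdot\nabla p)\,t_{ij}\Big).$$
Since $\lambda_i\lambda_j\,t_{ij}\cdot\nabla b=(\lambda_i-\lambda_j)b$, the operator $L$ maps $\mathbb P_n$ into itself. Integration by parts shows that $L$ is symmetric for the inner product $\int_Tb\,pp'$ and that its kernel consists of the constants. Its range is therefore $\{p\in\mathbb P_n:\int_Tbp=0\}$. ∎

*Proof of Proposition 4.* Choose $\varepsilon>0$ with $(1+2d\sqrt\varepsilon)^{d+1}\le5/4$. For each $j=0,\dots,d$, choose a weight $\theta^{(j)}$ as in Section 2.1, supported where $y_i<\varepsilon$ for all $i\ne j$. Denote the resulting operators by $E_i^{(j)}$, $P^{(j)}$ and $D^{(j)}$. Put
$$\mathcal Q=P^{(0)}P^{(1)}\cdots P^{(d)},\qquad K=E_0^{(0)}E_1^{(1)}\cdots E_d^{(d)} .$$
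By (3), $\|E_j^{(j)}\|\le1$ and $\|P^{(j)}-E_j^{(j)}\|\le2d\sqrt\varepsilon$. Hence $\|\mathcal Q-K\|\le1/4$.

The operator $K$ is compact. Indeed, $K=\sum_j\lambda_jK$. By Lemma 7 we may, modulo compact operators, move $\lambda_j$ through the product until it stands in front of $E_j^{(j)}$. The operator $\lambda_jE_j^{(j)}$ is compact.

Define $\mathcal D=\sum_jD^{(j)}P^{(j+1)}\cdots P^{(d)}$. Lemmas 5 and 6 and a telescoping sum give, for $q\in X_n$,
$$\mathcal Dq\in b\,\mathbb P_{n+1}^d,\qquad\operatorname{div}\mathcal Dq=q-\mathcal Qq,\qquad\|\nabla\mathcal Dq\|\le C\|q\|. \tag{11}$$
In particular $\mathcal Q$ maps $X_n^0$ into itself.

Let $\pi_n$ and $\pi$ be the orthogonal projections onto $X_n^0$ and $L^2_0(T)$. The union of the $X_n$ is dense in $L^2(T)$. Correcting means by multiples of $b$ shows that the union of the $X_n^0$ is dense in $L^2_0(T)$. So $\pi_n\to\pi$ strongly.

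Since $K$ is compact, there is $n_0$ with $\|(\pi-\pi_{n_0})K\|\le1/4$. The operator $R=(\pi-\pi_{n_0})\mathcal Q$ then has norm at most $1/2$, and it maps $X_n^0$ into itself for every $n\ge n_0$.

Let $n\ge n_0$ and $q\in X_n^0$. Put $g=(I-R)^{-1}q\in X_n^0$. Then $\|g\|\le2\|q\|$ and
$$q=\operatorname{div}\mathcal Dg+\pi_{n_0}\mathcal Qg .$$
The last term lies in the fixed finite-dimensional space $X_{n_0}^0$, on which Lemma 8 supplies a bounded right inverse. With (11), this proves the proposition for $n\ge n_0$. Lemma 8 also covers the finitely many $n<n_0$. ∎

## 3. Extension from faces

Let $S\subsetneq\{0,\dots,d\}$, possibly empty. For $\theta\in C_c^\infty(\operatorname{int}T)$, of any sign, define
$$\Phi_S(x,y)=\sum_{i\in S}\lambda_i(x)z_i+\rho_S(x)\,y,\qquad M_Sp(x)=\int\theta(y)\,p(\Phi_S(x,y))\,dy .$$
If $p\in\mathbb P_n$, then $M_Sp$ is a polynomial of degree at most $n$ in the independent variables $(\lambda_i)_{i\in S}$. If $\int\theta=1$, then $M_Sp=p$ on the face $S$. Put
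$$N_S(G)=\|G\|+\|\rho_S\nabla G\| .$$

**Lemma 9.** For each monomial $W$ in $\lambda_0,\dots,\lambda_d$ there is $C=C(W,\theta)$ such that $N_S(W\,M_Sp)\le C\|Wp\|$ for all polynomials $p$.

*Proof.* Let $Y=\operatorname{supp}\theta$. For $y\in Y$ and every $j$ we have $\lambda_j(\Phi_S(x,y))\ge c\max\{\lambda_j(x),\rho_S(x)\}$. Hence
$$W(x)+\rho_S(x)|\nabla W(x)|\le C\,W(\Phi_S(x,y)).$$
Integration by parts in $y$ gives
$$\rho_S\,\partial_{x_m}M_Sp=-\int\operatorname{div}_y\big(\theta\,\partial_{x_m}\Phi_S\big)\,p(\Phi_S)\,dy .$$
Consequently
$$|WM_Sp|+\rho_S|\nabla(WM_Sp)|\le C\int_Y|(Wp)(\Phi_S(x,y))|\,dy .$$
By Cauchy–Schwarz it remains to show that $\int_T\int_YF(\Phi_S(x,y))\,dy\,dx\le C\int_TF$ for $F\ge0$.

Substitute $x'=\Phi_S(x,y)$, so that $dy=\rho_S(x)^{-d}dx'$. We have $c\rho_S(x)\le\rho_S(x')\le\rho_S(x)$ and $|x-x'|\le C\rho_S(x)$. For fixed $x'$, the point $x$ therefore lies in a ball of radius $C\rho_S(x')$, and $\rho_S(x)^{-d}\le\rho_S(x')^{-d}$. Fubini's theorem completes the proof. ∎

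**Lemma 10.** Let $f$ be a face of $T$ with $1\le|f|\le d$, and let $g\in\mathbb P_n$ with $n\ge|f|+1$.

(a) Suppose $g$ vanishes on all proper subfaces of $f$. (This is no condition if $f$ is a vertex.) Then there are polynomials $G_i$, $i\in f$, of degree at most $n$ in the variables $(\lambda_j)_{j\in f}$, such that
$$\lambda_ib_f\text{ divides }G_i,\qquad\sum_{i\in f}G_i=g\ \text{ on }f,\qquad N_f(G_i)\le C\|g\| .$$

(b) Suppose $f$ is an edge and $g|_f$ has a double zero at both endpoints. Then there is a polynomial $G$ of degree at most $n$ in $(\lambda_j)_{j\in f}$, divisible by $b_f^2$, with $G=g$ on $f$ and $N_f(G)\le C\|g\|$.

*Proof.* Fix $\theta$ with $\int\theta=1$. Let $p\in\mathbb P_m$, $m\ge1$, vanish on the proper subfaces of $f$. Following [16], set
$$Bp=\sum_{S\subseteq f}(-1)^{|f\setminus S|}\frac{\rho_f}{\rho_S}M_Sp .$$
For $\emptyset\ne S\subsetneq f$, the polynomial $M_Sp$ in $(\lambda_i)_{i\in S}$ vanishes where $\rho_S=0$, so it is divisible by $\rho_S$. The term $S=\emptyset$ has degree at most one. Hence $Bp\in\mathbb P_m$, and $Bp=p$ on $f$.

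For $i\in f$, the terms for $S\not\ni i$ and $S\cup\{i\}$ cancel on $\lambda_i=0$. So $b_f$ divides $Bp$. Since $\rho_f\le\rho_S$, Lemma 9 gives $\|WBp\|\le C\|Wp\|$ for each fixed monomial $W$.

Now write $Bg=b_fp$. Then $p\in\mathbb P_{n-|f|}$ and $\|b_fp\|\le C\|g\|$.

(a) Number the vertices so that $f=\{0,\dots,r\}$. Let $S_i=\{0,\dots,i\}$ and $S_{-1}=\emptyset$. The polynomial
$$M_{S_i}p-M_{S_{i-1}}p+\lambda_iM_\emptyset p$$
vanishes on $\lambda_i=0$. It thus equals $\lambda_ip_i$ with $p_i\in\mathbb P_{n-|f|-1}$, and Lemma 9 gives $\|b_f\lambda_ip_i\|\le C\|g\|$. Moreover $\sum_i\lambda_ip_i=M_fp-\rho_fM_\emptyset p$, which equals $p$ on $f$. Take $G_i=\lambda_ib_fM_fp_i$ and apply Lemma 9 again.

(b) Here $p$ vanishes at the endpoints of $f$. So $Bp=b_fp'$ with $\|b_f^2p'\|\le C\|b_fp\|$. Take $G=b_f^2M_fp'$. ∎

These extensions produce velocities as follows. Let $G_i$ be as in (a), let $l\notin f$, and let $\partial_i$ denote differentiation in the variable $\lambda_i$. Then
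$$\operatorname{div}\big(\lambda_lG_i\,(z_l-z_i)\big)=G_i-\lambda_l\,\partial_iG_i,\qquad\|\nabla(\lambda_lG_i)\|\le CN_f(G_i). \tag{12}$$
The estimate holds because $\lambda_l\le\rho_f$. The divergence in (12) is divisible by $b_f$ and equals $G_i$ on $f$. The field contains the factor $\lambda_i\lambda_l$ and is parallel to $z_l-z_i$, so its normal component vanishes on $\partial T$.

*Proof of Theorem 3.* Let $k\ge d+2$. For each facet $f$, with opposite vertex $z_l$, apply Lemma 10(a) to $q$ and put
$$v_f=\sum_{i\in f}\lambda_lG_i\,(z_l-z_i).$$
This field has degree at most $k$, is divisible by $b$, and satisfies $\|\nabla v_f\|\le C\|q\|$. Its divergence equals $q$ on $f$ and vanishes on the other facets. Hence $q-\sum_f\operatorname{div}v_f\in X^0_{k-d-2}$, and Proposition 4 applies.

For smaller $k$, note that the restriction of $q$ to the facet $\lambda_i=0$ is divisible by $\hat b_i$. If $k\le d$, this forces $q=0$. If $k=d+1$, then $q=\sum_ic_i\hat b_i$ with $\sum_ic_i=0$, and we take $v=b\sum_ic_iz_i$. ∎

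## 4. Overlapping edge patches: proof of Theorem 1

### 4.1 Solving on one patch

**Lemma 11.** Let $e=[z_0,z_1]$ be an interior edge and $k\ge d+2$. Let $g$ be continuous and piecewise $\mathbb P_{k-1}$ on $\omega_e$. Suppose that $g$ has mean zero on each element and vanishes where $\lambda_0=\lambda_1=0$. Then there is $v\in V_k$, supported in $\omega_e$, with
$$\operatorname{div}v=g\ \text{ on }\omega_e,\qquad\|\nabla v\|\le C\|g\|_{\omega_e}.$$

*Proof.* We make one correction for each $m=0,\dots,d-1$. Assume that $g$ satisfies the hypotheses and vanishes on all faces of dimension less than $m$ in $\omega_e$.

By hypothesis, $g$ vanishes on the $m$-faces disjoint from $e$. Let $f$ be any other $m$-face in $\omega_e$. Apply Lemma 10(a) in one element of $\omega_e$ containing $f$, and regard the resulting $G_i$ as polynomials in the global hat functions.

These functions are continuous and vanish on elements not containing $f$. On each element containing $f$ they satisfy the bound of Lemma 10 in its scaled form, because any two such elements are related by an affine map fixing $f$.

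Define a set $L$ of vertices and a number $\nu$ as follows.

- If $f\supseteq e$, let $L$ consist of all vertices of $\omega_e$ outside $f$, and let $\nu=d-m$.
- If $f$ contains just one endpoint of $e$, let $L$ consist of the other endpoint, and let $\nu=1$.

In both cases, each element of $\omega_e$ containing $f$ has exactly $\nu$ vertices in $L$. Put
$$v_f=\frac1\nu\sum_{i\in f}\sum_{l\in L}\lambda_lG_i\,(z_l-z_i).$$
Each term contains the factor $\lambda_0\lambda_1$. This factor is supported in $\omega_e$, and it vanishes on $\partial\Omega$ because no boundary facet contains $e$. Thus $v_f\in V_k$. By (12), $\|\nabla v_f\|\le C\|g\|_{\omega_e}$, and throughout $\omega_e$
$$\operatorname{div}v_f=\sum_{i\in f}G_i-\frac1\nu\Big(\sum_{l\in L}\lambda_l\Big)\sum_{i\in f}\partial_iG_i .$$

The right side is continuous and equals $g$ on $f$. It is divisible by $b_f$, so it vanishes on every face not containing $f$. In particular it vanishes where $\lambda_0=\lambda_1=0$. It has mean zero on each element, since $v_f$ has zero normal component on element boundaries.

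Consequently $g-\sum_f\operatorname{div}v_f$ satisfies the hypotheses, vanishes on all faces of dimension at most $m$, and has norm at most $C\|g\|_{\omega_e}$. After the step $m=d-1$ the remainder vanishes on all element boundaries. Apply Proposition 4 on each element. ∎

### 4.2 Combining the patches

For an edge $e=[z_i,z_j]$ of a simplex $T$, define
$$\Pi_eq(x)=\Pi_{ij}q(x)=\int_0^1q\Big(\sum_{l\ne i,j}\lambda_lz_l+(\lambda_i+\lambda_j)\big((1-\tau)z_i+\tau z_j\big)\Big)d\tau .$$
This is the average over the chord through $x$ parallel to $e$. It is the $L^2(T)$-orthogonal projection onto the functions that are constant along these chords.

The formula shows that $\Pi_e$ preserves $\mathbb P_n$. It also shows, for continuous $q$, that $\Pi_eq=q$ where $\lambda_i=\lambda_j=0$, and that $\Pi_e$ commutes with restriction to any face containing $e$.

For the complete graph, the next lemma is a known spectral gap inequality for a Kac-type walk; see [8]. We include a proof by induction in the manner of [9].

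**Lemma 12.** Let $\mathcal E$ be a set of edges of a $d$-simplex $T$ that connects all its vertices. For $q\in L^2(T)$ with mean $\bar q$,
$$\|q-\bar q\|_T^2\le C(d)\sum_{e\in\mathcal E}\|q-\Pi_eq\|_T^2 .$$

*Proof.* Let $s_{ij}$ be the isometry of $L^2(T)$ that exchanges $\lambda_i$ and $\lambda_j$. Since $s_{ij}\Pi_{ij}=\Pi_{ij}$, we have $\|q-s_{ij}q\|\le2\|q-\Pi_{ij}q\|$. For distinct $i,j,l$ we have $\Pi_{il}=s_{ij}\Pi_{jl}s_{ij}$, and so
$$\|q-\Pi_{il}q\|\le\|q-\Pi_{jl}q\|+2\|q-\Pi_{ij}q\| .$$
It therefore suffices to treat the case where $\mathcal E$ contains all edges.

For $d=1$ we have $\Pi_eq=\bar q$. Let $d\ge2$, and let $\Sigma_i$ be the orthogonal projection that averages over the slices $\lambda_i=\text{const}$. These slices are $(d-1)$-simplices. Applying the induction hypothesis on each slice gives
$$\|q-\Sigma_iq\|^2\le C\sum_e\|q-\Pi_eq\|^2. \tag{13}$$

Define $J$ by $\Sigma_0[\phi(\lambda_1)]=(J\phi)(\lambda_0)$. By the symmetry between $\lambda_0$ and $\lambda_1$, the operator $J$ is a self-adjoint contraction on $L^2((0,1),(1-t)^{d-1}dt)$. A beta integral gives
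$$J(t^n)=\binom{n+d-1}{n}^{-1}(1-t)^n .$$
So the orthogonal polynomials form a complete set of eigenfunctions, with eigenvalues $(-1)^n\binom{n+d-1}{n}^{-1}$. For $n\ge1$ these have modulus at most $1/d$.

We may assume $\bar q=0$. Then $\|\Sigma_0\Sigma_1q\|\le\|q\|/d$, and hence
$$(1-1/d)\|q\|\le\|q-\Sigma_0\Sigma_1q\|\le\|q-\Sigma_0q\|+\|q-\Sigma_1q\| .$$
Now apply (13). ∎

### 4.3 Proof of Theorem 1

Let $k\ge2$ and $q\in Q_k^{LC}$, a space that contains $Q_k^{TH}$. Let $\bar q$ be the elementwise mean of $q$, and put
$$\mathcal S(q)=\sup_{0\ne v\in V_k}\frac{(\operatorname{div}v,q)}{\|\nabla v\|}.$$
We first prove
$$\|q-\bar q\|\le C\,\mathcal S(q). \tag{14}$$

*The case $k\ge d+2$.* For each interior edge $e$ define $g_e=q-\Pi_eq$ elementwise on $\omega_e$. The piecewise constant part of $q$ cancels in this difference. Any two elements of $\omega_e$ meet in a face containing $e$, so $g_e$ is continuous on $\omega_e$. By the properties of $\Pi_e$, it satisfies the other hypotheses of Lemma 11 too.

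Let $v_e$ be the resulting velocity, and put $v=\sum_ev_e$. Since $\Pi_e$ is an orthogonal projection,
$$(\operatorname{div}v,q)=\sum_e\|g_e\|_{\omega_e}^2=:\Lambda^2 .$$
Each element lies in at most $\binom{d+1}2$ patches, so $\|\nabla v\|\le C\Lambda$. Thus $\Lambda\le C\mathcal S(q)$. Lemma 12 and (H) give $\|q-\bar q\|\le C\Lambda$, which proves (14).

*The case $2\le k\le d+1$.* Here the classical test function suffices. With $t_e=z_j-z_i$, put
$$v=-\sum_{e=[z_i,z_j]\text{ interior}}\lambda_i\lambda_j\,(t_e\cdot\nabla q)\,t_e ,$$
where the gradient is taken elementwise. The derivative $t_e\cdot\nabla q$ is continuous on $\omega_e$, so $v\in V_k$. The normal component of $v$ vanishes on element boundaries, and therefore
$$(\operatorname{div}v,q)=\sum_e\int_{\omega_e}\lambda_i\lambda_j(t_e\cdot\nabla q)^2 .$$
By (H), the interior edges of each element span $\mathbb R^d$. Equivalence of norms on the fixed space $\mathbb P_d/\mathbb R$ and scaling give
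$$(\operatorname{div}v,q)\ge c\|q-\bar q\|^2,\qquad \|\nabla v\|\le C\|q-\bar q\|.$$
This proves (14) in the remaining cases.

*The element means.* If $k\ge d$, apply (F2) to $\bar q$. The resulting $w$ lies in $V_k$, and (14) gives
$$\|\bar q\|^2=(\operatorname{div}w,q)-(\operatorname{div}w,q-\bar q)\le C\|\bar q\|\,\mathcal S(q).$$
Hence $\|q\|\le C\mathcal S(q)$.

If $2\le k<d$ and $q\in Q_k^{TH}$, take $u$ and $w$ from (F1), as in [28]. Then
$$\|q\|^2=(\operatorname{div}w,q)-(u-w,\nabla q)\le C\|q\|\big(\mathcal S(q)+\|h\nabla q\|\big).$$
Since $k<d$, an inverse inequality gives $\|h\nabla q\|\le C\|q-\bar q\|$. Now (14) completes the proof. ∎

## 5. Scott–Vogelius elements: proof of Theorem 2

Let $d=3$. We introduce three kinds of finite-dimensional spaces, none depending on $k$.

- For a vertex $z$ and $j\in\{1,2\}$, let $\mathcal W_z^j$ consist of the continuous vector fields on $\omega_z$ that are elementwise homogeneous polynomials of degree $j$ in $x-z$ and vanish on the boundary facets containing $z$.
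- For an edge $e$, let $\mathcal W_e$ consist of the continuous piecewise affine vector fields on $\omega_e$ that vanish on $e$ and on the boundary facets containing $e$.

Here a boundary facet is a facet contained in $\partial\Omega$.

Let $\Theta\ge1$ be the least number with the following property. For each of these spaces $\mathcal W$, with patch $\omega$, every $\phi\in\operatorname{div}\mathcal W$ equals $\operatorname{div}w$ for some $w\in\mathcal W$ with $\|\nabla w\|_\omega\le\Theta\|\phi\|_\omega$. The number $\Theta$ is finite, and the defining condition on a patch is invariant under translation and scaling.

### Proof of (a)

On a fixed mesh the degrees $k\le5$ involve finitely many finite-dimensional spaces. So let $k\ge6$ and $q\in\operatorname{div}V_k$. We subtract divergences of fields in $V_k$ in several steps, and call each remainder $q$ again. In local constructions we scale the patch to unit diameter.

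**Step 0: means.** By (F2) we may assume that $q$ has mean zero on each element.

We preserve this property as follows. Each local field $v$ constructed below vanishes on at least one facet of every element of its patch. We replace it by
$$v-\sum_Fc_Fb_F^2n_F,\qquad c_F=\int_Fv\cdot n_F\Big/\int_Fb_F^2, \tag{15}$$
where $F$ runs over the facets interior to the patch and $n_F$ is a unit normal.

The new field lies in $V_k$, is supported in the same patch, and has zero flux through every facet. By the trace and Poincaré inequalities, its gradient has norm at most $C\|\nabla v\|$. On each element, $\nabla(b_F^2)$ vanishes on all edges and vanishes to third order at all vertices. So (15) does not change the vertex and edge data matched below.

**Step 1: vertices.** Write $q=\operatorname{div}u$ with $u\in V_k$, and fix a vertex $z$. Let $q^0$ and $q^1$ be the elementwise homogeneous Taylor terms of $q$ at $z$ of degrees $0$ and $1$. The Taylor term of $u$ of degree $j+1$ lies in $\mathcal W_z^{j+1}$, so $q^j\in\operatorname{div}\mathcal W_z^{j+1}$.

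For $j=0,1$ choose an $L^2(\omega_z)$-orthonormal basis $(\phi_{j\alpha})_\alpha$ of $\operatorname{div}\mathcal W_z^{j+1}$. Choose $w_{j\alpha}\in\mathcal W_z^{j+1}$ with $\operatorname{div}w_{j\alpha}=\phi_{j\alpha}$ and $\|\nabla w_{j\alpha}\|\le\Theta$. Put $\rho=1-\lambda_z$. Homogeneity and equivalence of norms give
$$|w_{j\alpha}|\le C\Theta\rho^{j+1},\qquad|\nabla w_{j\alpha}|\le C\Theta\rho^j. \tag{16}$$
Write $q^j=\sum_\alpha c_{j\alpha}\phi_{j\alpha}$. Each $c_{j\alpha}=(q^j,\phi_{j\alpha})$ is a linear combination, with bounded coefficients, of the derivatives of order $j$ at $z$ of the polynomials $q|_T$, $T\subset\omega_z$.

We claim that there are polynomials $\chi_{j\alpha}(\rho)$ of degree at most $k-1$, divisible by $(1-\rho)^3$, such that
$$\chi_{j\alpha}=c_{j\alpha}\rho^j+O(\rho^2),\qquad\|\chi_{j\alpha}\|_{\omega_z}+\|\rho\nabla\chi_{j\alpha}\|_{\omega_z}\le C\|q\|_{\omega_z}. \tag{17}$$
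Here and below, $O(\cdot)$ records only an order of vanishing.

To prove the claim, take $T\subset\omega_z$ and $\theta\in C_c^\infty(\operatorname{int}T)$. Then
$$M_{\{z\}}(q|_T)=\int\theta(y)\,q\big(z+\rho(y-z)\big)dy=q|_T(z)\int\theta+\rho\,\nabla q|_T(z)\cdot\int(y-z)\theta\,dy+O(\rho^2).$$
The four moments of $\theta$ appearing here can be prescribed arbitrarily, using combinations of four fixed weights on the reference element. Linear combinations of these polynomials in $\rho$ therefore satisfy (17), by Lemma 9 with $W=1$.

Their derivatives of order at most two at $\rho=1$ are bounded by $C\|q\|_{\omega_z}$, by integration by parts in $y$. We can thus subtract $\rho^2$ times a quadratic, with coefficients bounded by $C\|q\|_{\omega_z}$, to produce a triple zero at $\rho=1$. This preserves (17) and proves the claim.

Define
$$v_z=\sum_{j=0}^1\sum_\alpha\rho^{-j}\chi_{j\alpha}\,w_{j\alpha}$$
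on $\omega_z$, and extend it by zero. This field is piecewise polynomial of degree at most $k$, is divisible by $\lambda_z^3$, and vanishes on the boundary facets containing $z$. So $v_z\in V_k$. By (16) and (17),
$$\|\nabla v_z\|\le C\Theta\|q\|_{\omega_z},\qquad\operatorname{div}v_z=q^0+q^1+O(|x-z|^2).$$
At all other vertices, $\operatorname{div}v_z$ vanishes to second order.

Apply (15) to each $v_z$, and subtract $\sum_z\operatorname{div}v_z$ from $q$. The norm of $q$ grows by at most a factor $C\Theta$. Each $q|_T$ now vanishes, together with its gradient, at all vertices of $T$.

**Step 2: edges.** Again write $q=\operatorname{div}u$ with $u\in V_k$. Fix an edge $e$ and a point $x\in e$. We claim that the piecewise constant function $T\mapsto q|_T(x)$ on $\omega_e$ belongs to $\operatorname{div}\mathcal W_e$.

It is the divergence of the field $a(x')=\nabla u|_T(x)\,(x'-x)$, $x'\in T$. This field is continuous on $\omega_e$ and vanishes on the boundary facets containing $e$. If there is such a facet, then $a\in\mathcal W_e$. Otherwise, subtract from $a$ a globally affine divergence-free field that agrees with $a$ on $e$. Such a field exists because a trace-free matrix can have any prescribed action on one nonzero vector. This proves the claim.

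Choose an orthonormal basis $(\phi_\alpha)$ of $\operatorname{div}\mathcal W_e$. Choose $w_\alpha\in\mathcal W_e$ with $\operatorname{div}w_\alpha=\phi_\alpha$ and $\|\nabla w_\alpha\|\le\Theta$. Then $|w_\alpha|\le C\Theta\rho_e$ and $|\nabla w_\alpha|\le C\Theta$.

For $T\subset\omega_e$, let $G_T$ be the polynomial that Lemma 10(b) assigns to $q|_T$, regarded as a polynomial in the two hat functions of $e$. Put
$$G_\alpha=\sum_{T\subset\omega_e}|T|\;\phi_\alpha|_T\;G_T,\qquad v_e=\sum_\alpha G_\alpha w_\alpha .$$
Extended by zero, $v_e$ lies in $V_k$, and $\|\nabla v_e\|\le C\Theta\|q\|_{\omega_e}$. Its divergence is
$$\sum_\alpha\big(G_\alpha\phi_\alpha+w_\alpha\cdot\nabla G_\alpha\big).$$
This is divisible by $b_e$, so it vanishes on all other edges. At $x\in e$ we have $w_\alpha(x)=0$, and the numbers $G_\alpha(x)$ are the coefficients of $T\mapsto q|_T(x)$ in the basis $(\phi_\alpha)$. So on each element of $\omega_e$, the divergence equals $q$ along $e$.

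Apply (15) to each $v_e$, and subtract $\sum_e\operatorname{div}v_e$ from $q$. The norm again grows by at most a factor $C\Theta$.

**Step 3: elements.** Each $q|_T$ now has mean zero and vanishes on all edges of $T$. Theorem 3 removes it. Adding the fields from all steps gives $\gamma_k(\mathcal T)\le C\Theta^2$. ∎

### Proof of (b)

By (F2) on the unsplit mesh, we may assume that $q$ has mean zero on each unsplit tetrahedron $K$.

Guzmán and Neilan [19, Theorem 3.1] proved, for every $k\ge1$, that each mean-zero piecewise $\mathbb P_{k-1}$ function on the Alfeld split of $K$ is the divergence of a piecewise $\mathbb P_k$ field in $H^1_0(K)^3$. Part (a), applied to the split reference tetrahedron, shows that this field can be chosen with a bound independent of $k$. Piola transforms carry the bound to every $K$. ∎

### Proof of (c)

The vertex and edge patches of the Freudenthal meshes, with their boundary facets marked, fall into finitely many classes under translation and scaling. So $\Theta$ is bounded independently of the mesh size, and (a) covers all $k\ge6$.

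For $k=4,5$ we use the main theorem of [12]; see also [21]. It states that for each fixed $k\ge4$, the constant $\gamma_k(\mathcal T)$ is bounded on these meshes independently of the mesh size. ∎

## 6. The mesh condition cannot be dropped

In two dimensions, (H) is the condition that the mesh be "triangulated into the corners" [27]. We check that it is necessary there for uniformity in $k$.

Suppose a triangle $T=[z_0,z_1,z_2]$ has both sides at $z_0$ on $\partial\Omega$. Then $(\operatorname{div}v)|_T(z_0)=0$ for every $v\in V_k$. Let
$$r=\frac2{k(k+1)}\sum_{j=0}^{k-1}(j+1)^2P_j^{(1,0)}(2\lambda_0-1).$$
The Jacobi polynomials in this sum are orthogonal on $T$, with squared norms $|T|/(j+1)$. They take the value $j+1$ at $z_0$ and $(-1)^j$ on the opposite side.

For $p\in\mathbb P_{k-1}$, the average $\Pi_{12}p$ is a polynomial in $\lambda_0$ with the same value at $z_0$. It follows that
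$$(r,p)_T=\frac{2|T|}{k(k+1)}\,p(z_0),\qquad\|r\|_T^2=|T|,\qquad r=(-1)^{k-1}\ \text{ on }[z_1,z_2].$$
Extend $r$ outside $T$ by $(-1)^{k-1}(\lambda_1+\lambda_2)^{k-1}$. The resulting function $q$ is continuous and piecewise $\mathbb P_{k-1}$.

On the fixed mesh, $\|q\|_{\Omega\setminus T}\le Ck^{-1/2}$, and the mean of $q$ tends to zero as $k\to\infty$. Also $(\operatorname{div}v,q)_T=0$ for all $v\in V_k$. Subtracting the mean from $q$ gives
$$\beta(V_k,Q_k^{TH})\le Ck^{-1/2}.$$
So for $d=2$, condition (H) is necessary and sufficient. We do not claim that it is necessary for $d\ge3$.
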